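\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\Le}{\mathcal L^2}
\newcommand{\F}{\mathcal F_\e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sfrac}{s_{\mathrm{frac}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\tb}{\bar t}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Critical points of planar cohesive fracture energies]{Limits of critical points for a phase-field approximation of planar cohesive fracture energies}
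\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Phase-field models of cohesive fracture are justified by $\Gamma$-convergence, which does not describe the critical points found by numerical schemes. The limits of critical points have so far been identified only in one dimension. We identify them in the plane, assuming only bounds on the energy and on the displacement. The stresses obey a universal pointwise bound and converge strongly, the energy converges away from a rectifiable crack, and the limit is stationary. On the crack the cohesive law holds with a multiplicity: the opening is shared among an integer number of coinciding cracks, unless the traction equals the critical stress. We show that multiplicity two occurs, so that the limit need not be a critical point of the cohesive energy. For critical points of bounded Morse index the multiplicity is one throughout the softening range.
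\end{abstract}

\maketitle

\section{Introduction}

There are two classical ways of assigning an energy to a crack. In Griffith's theory a crack has a fixed cost per unit area, and its faces are free of traction. In Barenblatt's cohesive theory the cost depends on the opening. The faces then attract each other with a traction which starts at the strength of the material and decreases as they separate. Only the second theory contains a critical stress, which makes it the natural one for the study of nucleation; see \cite{BFM}.

Both theories lead to free-discontinuity energies, which in computations are replaced by phase-field functionals. The brittle case goes back to Ambrosio and Tortorelli \cite{AT}. A cohesive counterpart was obtained by Conti, Focardi and Iurlano \cite{CFI}. The cohesive phase-field models used in engineering \cite{LG,Wu} have recently been shown to have limits of the same form \cite{ACF,Col}. All these are $\Gamma$-convergence results, and so they concern global minimizers. The functionals are not convex, however, and algorithms return critical points. One therefore needs to know which equations the limits of critical points satisfy.

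For the Allen--Cahn functional the answer is the theorem of Hutchinson and Tonegawa \cite{HT}: an energy bound suffices to obtain a stationary interface with integer multiplicity. Less is known for fracture. For the Ambrosio--Tortorelli functional the one-dimensional case is treated in \cite{FLS,BMRb}. In higher dimensions, stationarity of the limit is proved in \cite{BMRa} assuming convergence of the energies, and in \cite{BRR}, in the plane, assuming convergence of their phase-field part. The condition on the crack faces is left open in \cite{BRR}. For cohesive energies, Bonacini and Iurlano \cite{BI} showed that critical points converge to critical points in dimension one, and they raised the question of higher dimensions. We know of no result on this question.

Here we answer it in dimension two, where the scalar model describes antiplane shear. We do not assume convergence of the energies. Section~\ref{ss:sharp} introduces the sharp model, Section~\ref{ss:pf} the phase-field functionals, and Section~\ref{ss:main} the results.

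\subsection{The sharp cohesive model and its critical points}\label{ss:sharp}
Let $\Omega\subset\R^2$ be open and bounded. We use the notation of \cite{AFP} for $BV$ functions, and we write $X^\perp=(-X_2,X_1)$ and $X\wedge Y=X^\perp\cdot Y$. In units where the shear modulus and the critical stress equal $1$, the cohesive energy of $u\in BV(\Omega)$ is
\[
\Phi(u)=\int_\Omega\phi(\nabla u)\dd x+|D^cu|(\Omega)+\int_{J_u}g(|[u]|)\dd\Ha,\qquad
\phi(\xi)=\begin{cases}\frac12|\xi|^2&\text{if }|\xi|\le1,\\ |\xi|-\frac12&\text{if }|\xi|>1.\end{cases}
\]
The density $g$, specified below, is concave and of class $C^1$, with $g(0)=0$ and $g'(0)=1$.

Let $\sigma$ be a bounded divergence-free field and let $u\in BV\cap L^\infty$. Then $(\sigma,Du):=\dive(u\sigma)$ is a measure, and $|(\sigma,Du)|\le\|\sigma\|_\infty|Du|$. Its absolutely continuous part is $\sigma\cdot\nabla u\,\Le$ and its jump part is $[u]\,\sigma\cdot\nu\,\Ha\res J_u$; see \cite{Anz,CDC}. Here $\sigma\cdot\nu$ is the normal trace on a rectifiable set. Writing locally $\sigma=(\nabla\psi)^\perp$ with $\psi$ Lipschitz, it is the tangential derivative of $\psi$ in the direction $-\nu^\perp$.

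The \emph{stress} of $u$ is $\sigma=\nabla\phi(\nabla u)$. Let $\nu^c$ be the polar of $D^cu$. Given a rectifiable set $\Sigma$ with normal $\nu$ and a density $\Theta$ on it, we set
\[
T(u,\Sigma,\Theta)=\bigl(\phi(\nabla u)\Id-\sigma\otimes\nabla u\bigr)\Le+(\Id-\nu^c\otimes\nu^c)|D^cu|+\Theta(\Id-\nu\otimes\nu)\Ha\res\Sigma .
\]
We call $u\in BV\cap L^\infty$ a \emph{critical point} of $\Phi$ if
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\dive\sigma=0$;
\item\label{C2} the Cantor part of $(\sigma,Du)$ is $|D^cu|$;
\item\label{C3} $\sigma\cdot\nu=g'(|[u]|)\sgn[u]$ holds $\Ha$-a.e.\ on $J_u$;
\item\label{C4} $\dive T(u,J_u,g(|[u]|))=0$.
\end{enumerate}
The first three conditions are the planar form of those in \cite{BDG,BI}, and \ref{C3} is the cohesive law. Condition \ref{C4} is stationarity under inner variations. It governs the path of the crack.

\subsection{The phase-field functionals}\label{ss:pf}
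The material is described by a function $m$ such that
\begin{enumerate}[label=($m$\arabic*)]
\item\label{m1} $m\in C([0,1])\cap C^\infty((0,1])$, $m(0)=1$, $m(1)=0$, and $m'<0$ in $(0,1)$;
\item\label{m2} $m$ is convex;
\item\label{m3} $(tm'/m)'<0$ in $(0,1)$.
\end{enumerate}
In terms of $f(v)=m((1-v)^2)/(1-v)$, these are the hypotheses ($f$1)--($f$6) of \cite{BI}, with critical stress $1$ and with $f$ smooth rather than $C^2$. Examples are $m(t)=1-t^\alpha$ with $0<\alpha\le1$. The surface density is
\begin{equation}\label{eq:g}
g(s)=\inf\Bigl\{\frac12\int_\R\Bigl(\frac{m^2(W^2)}{W^2}|\alpha'|^2+W^2+|W'|^2\Bigr):\ W\in H^1(\R;[0,1]),\ \int_\R\alpha'=s\Bigr\},
\end{equation}
with the convention $0/0=0$. For $\tau\in(0,1)$ put
\begin{equation}\label{eq:SL}
S(\tau)=\int_0^{m^{-1}(\tau)}\frac{\tau\dd t}{m\sqrt{m^2-\tau^2}},\qquad
L(\tau)=\int_0^{m^{-1}(\tau)}\frac{m\dd t}{\sqrt{m^2-\tau^2}} .
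\end{equation}
The following is \cite[Propositions 3.2, 3.3, 3.6 and 3.7]{BI} in the variable $t=(1-v)^2$; see also \cite{BCI}.

\begin{proposition}\label{prop:g}
Let $\sfrac=\pi/(2|m'(1)|)\in(0,\infty]$. Then $S$ is a decreasing bijection from $(0,1)$ onto $(0,\sfrac)$. The function $g$ is of class $C^1$, it equals $1$ on $[\sfrac,\infty)$, and
\[
g(S(\tau))=L(\tau),\qquad g'(S(\tau))=\tau .
\]
For $0<s<\sfrac$ the infimum in \eqref{eq:g} is attained by a pair with $\alpha$ nondecreasing and $\max W<1$.
\end{proposition}

We work with the damage variable $w=1-v$ and always write $t=w^2$. To allow for a residual stiffness we fix $\lambda_\e\in[0,1)$ with $\lambda_\e\to0$; the choice $\lambda_\e=0$ is admitted. For $0<\e\le1$ we set
\[
m_\e=\sqrt{\lambda_\e^2+(1-\lambda_\e^2)m^2},\qquad h(w)=\frac{w^2}{m_\e^2(w^2)},\qquad k(w)=\sqrt{\e+h(w)},
\]
\[
\F(u,w)=\int_\Omega e_\e\dd x,\qquad e_\e=\frac12\Bigl(\frac{\e}{k^2(w)}|\nabla u|^2+\frac{w^2}\e+\e|\nabla w|^2\Bigr).
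\]
For $\lambda_\e=0$ the stiffness $\e/k^2$ equals $\e f^2/(1+\e f^2)$. This is the rational degradation function of \cite{Wu}, which we use in place of the truncation of $\e f^2$ adopted in \cite{CFI,BI}. The $\Gamma$-limit is $\Phi$ for both choices \cite{CFI,ACF,Col}.

By a \emph{critical point} of $\F$ we mean a pair of smooth functions on $\Omega$, with $0<w<1$, which solves
\begin{equation}\label{eq:EL}
\dive\sigma=0,\qquad \e^2\Delta w=w-k(w)k'(w)|\sigma|^2,\qquad\text{where }\ \sigma=\frac{\e\nabla u}{k^2(w)} .
\end{equation}
No boundary condition is imposed. By the strong maximum principle, in a connected domain the requirement $w>0$ only discards the solutions with $w\equiv0$. These have to be discarded: for them $u$ is an arbitrary harmonic function, which in general violates \ref{C1} where $|\nabla u|>1$. Throughout the paper we use the fields
\[
p=\e\nabla w,\qquad q=k(w)\sigma,\qquad\text{so that}\qquad 2\e e_\e=|p|^2+|q|^2+w^2 .
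\]

\subsection{Main results}\label{ss:main}
The first theorem describes all limits of critical points.

\begin{theorem}\label{thm:main}
Let $(u_\e,w_\e)$ be critical points of $\F$, with stresses $\sigma_\e$, along a sequence $\e\to0$. Assume that
\begin{equation}\label{eq:bound}
\F(u_\e,w_\e)+\|u_\e\|_{L^\infty(\Omega)}\le M .
\end{equation}
Then, along a subsequence, $(u_\e,w_\e)\to(u,0)$ in $L^1(\Omega)$ with $u\in BV(\Omega)$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The stresses $\sigma_\e$ are locally uniformly bounded and converge strongly in $L^2_{\rm loc}$ to $\sigma=\nabla\phi(\nabla u)$. Conditions \ref{C1} and \ref{C2} hold.
\item There are a countably $\Ha$-rectifiable set $\Sigma$ with $\Ha(J_u\setminus\Sigma)=0$ and a function $\Theta:\Sigma\to(0,\infty)$ such that, in $\Omega$,
\[
e_\e\Le\overset*\rightharpoonup\phi(\nabla u)\Le+|D^cu|+\Theta\,\Ha\res\Sigma,\qquad \dive T(u,\Sigma,\Theta)=0 .
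\]
\item At $\Ha$-a.e.\ point of $\Sigma$ the traction $\tau=\sigma\cdot\nu$ satisfies one of the following.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item $0<|\tau|<1$, and there is an integer $N\ge1$ such that
\[
\tau=g'\Bigl(\frac{|[u]|}N\Bigr)\sgn[u],\qquad \Theta=N\,g\Bigl(\frac{|[u]|}N\Bigr).
\]
\item $\tau=0$, $\Theta=N$ is an integer, and $[u]=s_1+\dots+s_N$ with $\sfrac\le|s_i|\le2M$ for all $i$.
\item $|\tau|=1$ and $[u]=\tau\Theta$.
\end{enumerate}
\end{enumerate}
\end{theorem}

In cases (I) and (II) the crack consists of $N$ coinciding cracks, each of which obeys the cohesive law. Case (II) cannot occur if $2M<\sfrac$. Case (III) is a slip at the critical stress. It is the limit of (I) as $N\to\infty$, and there we set $N=\infty$. Since $g(s)/s$ is strictly decreasing and $g\le1$, we have $\Theta\ge g(|[u]|)$, with equality exactly when $N=1$. So the energy densities converge to that of $u$ if and only if $N=1$ almost everywhere, and in that case $u$ is a critical point of $\Phi$.

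The \emph{Morse index} of a critical point is the supremum of the dimensions of the subspaces of $C_c^\infty(\Omega)^2$ on which the second variation of $\F$ is negative definite. It is zero for local minimizers.

\begin{theorem}\label{thm:index}
If in Theorem~\ref{thm:main} the Morse indices of $(u_\e,w_\e)$ are bounded, then $N=1$ at $\Ha$-a.e.\ point of $\Sigma$ where $0<|\tau|<1$. At such points the cohesive law \ref{C3} holds and $\Theta=g(|[u]|)$.
\end{theorem}

Without a bound on the index the multiplicity cannot be removed. Thus the one-dimensional statement that critical points converge to critical points is false in the plane.

\begin{theorem}\label{thm:example}
There are a rectangle $\Omega$ centred at the origin, a number $s\in(0,\sfrac)$, and a sequence of critical points satisfying \eqref{eq:bound}, with $\e\to0$, whose displacements converge to
\[
u(x)=g'(s)\,x_2+s\sgn x_2 .
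\]
Here $N=2$ on $J_u$. Since $g'(2s)<g'(s)$, the function $u$ is not a critical point of $\Phi$.
\end{theorem}

The analysis rests on a pointwise estimate, which needs no bound on the energy or on $u$.

\begin{theorem}\label{thm:grad}
There is a constant $C$, depending only on $m$, such that every critical point of $\F$ satisfies
\begin{equation}\label{eq:grad}
|p|^2+|q|^2+2|p\wedge q|\le w^2+C\e\Bigl(1+\frac1{\dist(x,\partial\Omega)}\Bigr)\qquad\text{if }\dist(x,\partial\Omega)>4\e .
\end{equation}
\end{theorem}

We now describe the proofs. Inequality \eqref{eq:grad} plays the role of Modica's estimate \cite{Mod} and of the discrepancy bound in \cite{HT}. Such estimates fail for general systems \cite{Smy}, and this is a main obstacle in the vectorial Allen--Cahn theory; see \cite{Bet,BLO}. Two facts make an estimate possible here. First, we apply the maximum principle to the squared sum of the singular values of the matrix $(p,q)$, which is the left-hand side of \eqref{eq:grad}, and not to its Euclidean norm. Second, $g$ is a distance for the metric $\frac14\mathrm dt^2+m^2(t)\mathrm du^2$, and \ref{m2} says that this metric has nonpositive curvature.

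In the plane the stress-energy tensor has a potential $\Psi_\e$. Smyrnelis \cite{Smy} observed that a Modica estimate makes such a potential convex. We define $\Sigma$ as the set where the limit of $\Psi_\e$ is not differentiable. Away from $\Sigma$ the damage is small, and a duality argument gives strong convergence. Near $\Sigma$ we use $\partial_\nu\Psi_\e$ as a new normal coordinate, as in the partial Legendre transform. This unfolds all the transition layers at once, whatever their mutual distances. The term $|p\wedge q|$ in \eqref{eq:grad} bounds the tangential variation of the unfolded solution by the Monge--Amp\`ere measure of $\Psi_\e$, which is small. The limit is therefore one-dimensional, and it solves an ordinary differential equation.

Theorem~\ref{thm:index} follows by transferring opening from one layer to the next. It is a counterpart of multiplicity-one theorems for the Allen--Cahn equation such as \cite{CM}, but its mechanism is the concavity of $g$.

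\begin{remark}
The results are interior, and they use in an essential way both the dimension two and the rational form of the stiffness. Theorem~\ref{thm:index} makes no claim where $\tau=0$ or $|\tau|=1$. In particular, we do not know whether case (III) can occur for stable critical points.
\end{remark}

\begin{remark}
The difficulty lies in the lack of energy convergence. Indeed, suppose that \eqref{eq:bound} holds, that $u_\e\to u$, and that $\F(u_\e,w_\e)\to\Phi(u)$, as is assumed in \cite{BMRa} for the brittle model. Then $u$ is a critical point of $\Phi$, by the following argument, which works in every dimension and also for the stiffness of \cite{BI}.

Take $\varphi$ and $X$ smooth with compact support, and let $u^s$ be one of $u+s\varphi$, $(1+s\varphi)u$, $u\circ(\mathrm{id}+sX)^{-1}$. Apply the same variation to $u_\e$, and in the third case to $w_\e$ as well. The first derivative of $\F$ vanishes at $s=0$, and the second is bounded uniformly in $\e$ for small $s$. The $\Gamma$-liminf inequality gives $\Phi(u^s)\le\Phi(u)+Cs^2$. Since $\phi$ and $g$ are Lipschitz and $C^1$, the map $s\mapsto\Phi(u^s)$ is differentiable at $0$, so its derivative vanishes. The first variation gives \ref{C1} and the third gives \ref{C4}. The second shows that the singular part of $(\sigma,Du)$ is $|D^cu|+g'(|[u]|)|D^ju|$, which is \ref{C2} and \ref{C3}.
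\end{remark}

\medskip\noindent\textbf{Structure of the paper.}
Theorem~\ref{thm:grad} is proved in Section~\ref{s:system}. Section~\ref{s:prelim} introduces the convex potential and the set $\Sigma$. Theorems~\ref{thm:main}, \ref{thm:index} and \ref{thm:example} are proved in Sections~\ref{s:main}, \ref{s:index} and \ref{s:example}, respectively.

\section{Analysis of the system satisfied by critical points}\label{s:system}

The function $m_\e$ is convex and nonincreasing, with $m_\e(0)=1$, $m\le m_\e\le1$ and $|m_\e'|\le|m'|$. We introduce three functions of $w$:
\[
\beta=\frac h{k^2}=\frac{w^2}{w^2+\e m_\e^2},\qquad \gamma_0=\frac{wh'}{2h}=1-\frac{2tm_\e'(t)}{m_\e(t)},\qquad \gamma=\frac{wk'}k=\beta\gamma_0 .
\]
The second equation in \eqref{eq:EL} then reads
\begin{equation}\label{eq:ELw}
\e^2w\Delta w=w^2-\gamma|q|^2=w^2-\gamma_0h|\sigma|^2 .
\end{equation}
By convexity $t|m_\e'|\le1-m_\e$. This and a direct computation give
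\begin{equation}\label{eq:gamma}
1\le\gamma_0\le\frac{2-m_\e}{m_\e},\qquad w\gamma_0'=\gamma_0^2-1-\frac{4t^2m_\e''}{m_\e}\le\gamma_0^2-1,\qquad w\beta'=2\gamma_0\beta(1-\beta).
\end{equation}
In this section $(u,w)$ is a critical point of $\F$. The first lemma is the classical inequality for a Schr\"odinger operator which has a positive solution.

\begin{lemma}\label{lem:barta}
For every Lipschitz function $\varphi$ with compact support in $\Omega$,
\[
\int\Bigl(\frac{|p|^2}{2w^2}+\frac{|\sigma|^2}{m_\e^2}\Bigr)\varphi^2\dd x\le\int\bigl(\varphi^2+2\e^2|\nabla\varphi|^2\bigr)\dd x .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ELw}, $\e^2\Delta\log w=1-|p|^2/w^2-\gamma_0|\sigma|^2/m_\e^2$. Multiply by $\varphi^2$, integrate by parts, and use Young's inequality and $\gamma_0\ge1$.
\end{proof}

Until the end of the proof of Theorem~\ref{thm:grad} we use the variable $x/\e$. Thus
\[
p=\nabla w,\qquad \nabla u=k^2\sigma,\qquad \Delta w=w-kk'|\sigma|^2 .
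\]
We set
\[
X=p+q^\perp,\quad Y=p-q^\perp,\quad J=p\cdot q^\perp,\quad Z=|X|^2,\quad z=\frac Z{w^2},\quad \xi=Z-w^2 .
\]
Replacing $u$ by $-u$ exchanges $X$ and $Y$. The left-hand side of \eqref{eq:grad} is $\max\{|X|^2,|Y|^2\}$, and $|Y|^2=Z-4J$.

\begin{lemma}\label{lem:identity}
Let $\Gamma=w^2k\,(1/k)''=\gamma^2+\gamma-w\gamma'$. Where $X\neq0$,
\begin{equation}\label{eq:xi}
\Delta\xi=\frac{|\nabla\xi|^2+2wY\cdot\nabla\xi}Z+2KJ,\qquad K:=1-\gamma+z\Gamma-\frac2z .
\end{equation}
\end{lemma}

\begin{proof}
The field $b=\sigma^\perp$ satisfies $\curl b=0$ and $\dive(k^2b)=0$. Hence, for every smooth $F$,
\begin{equation}\label{eq:divF}
\dive(F(w)b)=k\,(F/k^2)'J .
\end{equation}
Put $B=k'b$. Since $X=\nabla w+kb$, the equation for $w$ and \eqref{eq:divF} give
\[
\dive X=w-B\cdot X,\qquad \curl X=B\cdot X^\perp,\qquad \dive B=-\frac{\Gamma J}{w^2}.
\]
If $\theta$ is a local determination of the argument of $X$, then
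\[
\nabla\log|X|-(\nabla\theta)^\perp=\frac{X\dive X-X^\perp\curl X}{|X|^2}=\frac{wX}Z-B .
\]
Taking the divergence, $\Delta\log|X|=\dive(wX/Z)+\Gamma J/w^2$. Therefore
\[
\frac12\Delta Z=Z\Delta\log|X|+\frac{|\nabla Z|^2}{2Z}=\dive(wX)+z\Gamma J+\frac1Z\Bigl(\frac12|\nabla Z|^2-wX\cdot\nabla Z\Bigr).
\]
By \eqref{eq:divF} with $F=wk$ we have $\dive(wX)=\frac12\Delta w^2+(1-\gamma)J$. Since $\nabla Z=\nabla\xi+2wp$ and $2p-X=Y$, the last bracket equals $\frac12|\nabla\xi|^2+wY\cdot\nabla\xi-2w^2J$. This proves \eqref{eq:xi}.
\end{proof}

\begin{lemma}\label{lem:K}
If $\xi\ge0$, then $K\ge-1-CZ/(w^2+\e)$, with $C$ depending only on $m$. If $\xi\ge26\e$ and $w^2\ge26\e$, then
\begin{equation}\label{eq:K}
K\ge\frac{2\xi}Z,\qquad z\gamma-1\ge\frac\xi{2Z}.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{eq:gamma} we get
\[
\Gamma\ge\gamma+\beta-3\beta(1-\beta)\gamma_0^2,\qquad \beta(1-\beta)\gamma_0^2\le\frac{4\e w^2}{(w^2+\e m_\e^2)^2}.
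\]
For $z\ge1$ it follows that
\[
K\ge1+z\beta-\frac2z-\frac{12\e Z}{(w^2+\e m_\e^2)^2}.
\]
Since $w^2+\e m_\e^2\ge c(w^2+\e)$ with $c=c(m)>0$, the first claim follows. Using $1-\beta\le\e/w^2$ we also obtain
\[
K\ge\frac{2(z-1)}z+(z-1)-\frac{13z\e}{w^2},\qquad z\gamma-1\ge(z-1)-\frac{z\e}{w^2}.
\]
If $\xi,w^2\ge26\e$, then $\xi w^2/(\xi+w^2)\ge13\e$, that is, $13z\e/w^2\le z-1$. As $z-1\ge(z-1)/z=\xi/Z$, this gives \eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
All constants in this proof depend only on $m$.

\smallskip\noindent\textit{Step 1: a rough bound.}
Let $G^2=\max\{|X|^2,|Y|^2\}/(w^2+\e)$. We claim that there is $C_0\ge1$ such that $G^2(x_0)\le C_0$ whenever $\overline B_2(x_0)$ lies in the rescaled domain.

We use the usual point-picking argument. Let $x_1$ maximize $(1-|x-x_0|)G(x)$ on $\overline B_1(x_0)$. We may assume that the maximum is at least $2$. Put $G_1=G(x_1)\ge G(x_0)$, $\rho=1/G_1$ and $\omega_1^2=w^2(x_1)+\e$. On $B_\rho(x_1)$ we have $G\le2G_1$. Since $|\nabla\log(w^2+\e)|\le2G$, we also have $w^2+\e\le e^4\omega_1^2$ there.

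At a point of $B_\rho(x_1)$ where $\xi>0$ and $J\ge0$ we have $|Y|^2\le Z$ and $J\le Z/4$. There \eqref{eq:xi} and Lemma~\ref{lem:K} give
\[
\Delta\xi\ge-w^2+2KJ\ge-C\omega_1^2G_1^4 .
\]
The same holds with $X$ and $Y$ exchanged. So $\bar\xi=\max\{|X|^2-w^2,|Y|^2-w^2,0\}$ satisfies $\Delta\bar\xi\ge-C\omega_1^2G_1^4$ in $B_\rho(x_1)$ in the viscosity sense, and hence in distributions. Moreover $\bar\xi(x_1)\ge\frac34\omega_1^2G_1^2$ and $\bar\xi\le e^4\omega_1^2G^2$. The mean value inequality on $B_{\delta\rho}(x_1)$ gives
\[
\frac34\le\frac{e^4}{\pi\delta^2}\int_{B_\rho(x_1)}G^2\dd x+C\delta^2\qquad\text{for all }\delta\in(0,1).
\]
Thus $\int_{B_\rho(x_1)}G^2\ge c>0$.

On the other hand, $G^2\le2|p|^2/w^2+2|\sigma|^2/m_\e^2$. Apply Lemma~\ref{lem:barta} with the logarithmic cutoff which equals $1$ on $B_\rho(x_1)$ and vanishes outside $B_{\sqrt\rho}(x_1)$. This gives $\int_{B_\rho(x_1)}G^2\le C/\log G_1$. Hence $G_1\le C$, and the claim follows.

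\smallskip\noindent\textit{Step 2: the maximum principle.}
Take the point under consideration as the origin, and let $2R>4$ be its rescaled distance from the boundary. Step 1 applies at every point of $B_R$. Let
\[
\eta(x)=\frac{AR}{R^2-|x|^2},\qquad\text{so that}\qquad|\nabla\eta|\le\frac{2\eta^2}A,\quad |\Delta\eta|\le\frac{8\eta^3}{A^2},
\]
where $A\ge1$ is to be chosen. We claim that
\begin{equation}\label{eq:claim}
\max\{|X|^2,|Y|^2\}-w^2-\eta w\le27C_0\e\qquad\text{in }B_R .
\end{equation}
At the origin this is \eqref{eq:grad}.

Suppose that \eqref{eq:claim} fails. Since $w>0$ on $\overline B_R$, the left-hand side has an interior maximum point. Replacing $u$ by $-u$ if necessary, we may assume that $J\ge0$ at this point, which is then a maximum point of $\xi-\eta w$. There $\xi>27C_0\e+\eta w$ and $Z\le C_0(w^2+\e)$. It follows that
\[
w^2\ge26\e,\qquad Z\le2C_0w^2,\qquad \eta\le2C_0,
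\]
and that \eqref{eq:K} holds. Also $\nabla\xi=\eta p+w\nabla\eta$, $Y\cdot p=|p|^2-J$ and $Z=|p|^2+|q|^2+2J$. From \eqref{eq:xi} and \eqref{eq:ELw} we get
\[
0\ge\Delta(\xi-\eta w)\ge\frac{\eta w}Z\Bigl(|p|^2+(z\gamma-1)|q|^2-4J\Bigr)+2KJ-C\bigl(|\nabla\eta|+|\Delta\eta|\bigr).
\]
By \eqref{eq:K}, $2KJ\ge4J\xi/Z\ge4J\eta w/Z$. Since $|p|^2+|q|^2\ge Z/2$, we conclude that
\[
0\ge\frac{\eta w\xi}{4Z}-\frac{C\eta^2}A\ge\eta^2\Bigl(\frac1{8C_0}-\frac CA\Bigr).
\]
This is false for $A$ large, which proves \eqref{eq:claim}.
\end{proof}

We return to the original variables. The last lemma of this section concerns the region where the material is almost broken. Let $\kappa>2|m'(1)|$. Since $0\le k'/k^2\le(m_\e+2t|m'|)/t$, for every $w_0<1$ close enough to $1$ and all small $\e$ we have $k'\le\kappa k^2$ on $[w_0,1)$. Hence
\begin{equation}\label{eq:I}
I(w):=\frac{k(w_0)}\kappa+\int_{w_0}^wk^2\qquad\text{satisfies}\qquad \frac k\kappa\le I\le Ck^2\quad\text{on }[w_0,1),
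\end{equation}
with $C$ independent of $\e$.

\begin{lemma}\label{lem:barrier}
Let $A$ be a $C^2$ function such that $A''\le-\kappa^2A^+-\delta$ on the range of $u$, where $\delta\ge0$. Then
\[
\e\dive\bigl(A'(u)I(w)\sigma-A(u)p\bigr)\le-wA(u)-\delta I(w)|q|^2\qquad\text{in }\{w>w_0\}.
\]
\end{lemma}

\begin{proof}
Since $I'=k^2$, the two terms containing $\sigma\cdot p$ cancel, and by \eqref{eq:EL} the left-hand side equals $-wA+(Akk'+A''Ik^2)|\sigma|^2$. Finally, $Akk'\le A^+\kappa k^3\le\kappa^2A^+Ik^2$.
\end{proof}

\section{Preliminary properties of sequences of critical points}\label{s:prelim}

In Sections~\ref{s:prelim}--\ref{s:index} we assume \eqref{eq:bound}, and we pass to subsequences without relabelling. Let $\chi(t)=\int_t^1m$, so that $0<\chi\le m$ on $[0,1)$, and put
\[
V_\e=\bigl(t_\e,\chi(t_\e)u_\e\bigr),\qquad t_\e=w_\e^2 .
\]
We have $\e\nabla t_\e=2w_\e p$, $\e\nabla u_\e=kq$ and $\chi k\le m_\e k\le\sqrt{w_\e^2+\e}$. So each component $V$ of $V_\e$ satisfies
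\begin{equation}\label{eq:V}
\nabla V=\frac{\sqrt{w_\e^2+\e}}\e\,(c_1p+c_2q),\qquad |c_1|+|c_2|\le C(M).
\end{equation}
In particular $|\nabla V_\e|\le C(e_\e+1)$. Since $w_\e\to0$ in $L^2$, compactness in $BV$ gives $u_\e\to u$ in $L^1(\Omega)$ with $u\in BV(\Omega)$.

All the remaining statements are local, so we work in a ball $B\Subset\Omega$. By Theorem~\ref{thm:grad} there is $\Lambda\ge1$ such that, in $B$ and for small $\e$,
\begin{equation}\label{eq:Xi}
\Xi:=\omega^2-|p|^2-|q|^2>2|p\wedge q|,\qquad\text{where }\omega:=\sqrt{w_\e^2+\Lambda\e}.
\end{equation}
In particular $|\sigma_\e|^2\le\omega^2/k^2\le\Lambda$. We may assume that $\sigma_\e\overset*\rightharpoonup\sigma$ in $L^\infty$; the field $\sigma$ will be identified in Proposition~\ref{prop:bulk}. It is divergence-free, and $|\sigma|\le1$ by Lemma~\ref{lem:barta}.

By \eqref{eq:EL} the stress-energy tensor
\[
T_\e=e_\e\Id-\frac1\e(p\otimes p+q\otimes q)
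\]
is divergence-free. It is also symmetric, so $T_\e+\frac\Lambda2\Id=(\Delta\Psi_\e)\Id-D^2\Psi_\e$ for a smooth function $\Psi_\e$ on $B$. Explicitly,
\begin{equation}\label{eq:Psi}
D^2\Psi_\e=\frac1\e\Bigl(\frac\Xi2\Id+p\otimes p+q\otimes q\Bigr),\qquad \Delta\Psi_\e=\frac{\omega^2}\e,\qquad e_\e=\Delta\Psi_\e-\frac\Lambda2-\frac\Xi{2\e}.
\end{equation}
Thus $D^2\Psi_\e$ is positive definite. The next estimate is the reason for the term $|p\wedge q|$ in Theorem~\ref{thm:grad}.

\begin{lemma}\label{lem:jac}
Let $y=\partial_\nu\Psi_\e$ for a fixed unit vector $\nu$, and let $V$ be a component of $V_\e$. Then
\[
|\nabla V|\le C\Delta\Psi_\e,\qquad |\nabla V\wedge\nabla y|\le C\det D^2\Psi_\e .
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:V}, since $|p|,|q|\le\omega$. Next, $\e\nabla y=\frac\Xi2\nu+(p\cdot\nu)p+(q\cdot\nu)q$. By \eqref{eq:Xi}, both $|p\wedge\nabla y|$ and $|q\wedge\nabla y|$ are at most $\omega\Xi/\e$. Hence $|\nabla V\wedge\nabla y|\le C\omega^2\Xi/\e^2$. Finally,
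\[
\e^2\det D^2\Psi_\e=\frac{\Xi^2}4+\frac\Xi2\bigl(|p|^2+|q|^2\bigr)+|p\wedge q|^2\ge\frac{\omega^2\Xi}4 .\qedhere
\]
\end{proof}

The Hessians $D^2\Psi_\e$ are bounded in $L^1(B)$. After subtracting affine functions, $\Psi_\e$ converges locally uniformly to a convex function $\Psi$. We define
\[
\Sigma=\{x:\ \Psi\text{ is not differentiable at }x\}.
\]
The weak$^*$ limit $T$ of $T_\e$ determines $\Psi$ up to a quadratic polynomial, so $\Sigma$ does not depend on $B$ or $\Lambda$.

We recall some standard facts on convex functions \cite{AA,AFP}. The set $\Sigma$ is countably $\Ha$-rectifiable, and it coincides with the jump set of $\nabla\Psi\in BV_{\rm loc}$ up to a countable set. At a jump point the subdifferential $\partial\Psi(x)$ is a segment parallel to the normal $\nu(x)$. We denote its length by $\Theta(x)$. Then
\begin{equation}\label{eq:hess}
D^2\Psi\res\Sigma=\Theta\,\nu\otimes\nu\,\Ha\res\Sigma,
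\end{equation}
and the rest of $D^2\Psi$ vanishes on sets of $\sigma$-finite length.

\begin{lemma}\label{lem:clear}
If $x_0\notin\Sigma$ and $\delta\in(0,1)$, there is a neighbourhood of $x_0$ in which $w_\e\le\delta$ for all small $\e$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are $x_\e\to x_0$ with $w_\e(x_\e)>\delta$. Since $|p|\le2$, we have $w_\e\ge\delta/2$ on $B_\rho(x_\e)$ with $\rho=\delta\e/4$. By \eqref{eq:Psi} and the divergence theorem,
\[
\frac{\pi\delta^3}{16}\rho\le\int_{B_\rho(x_\e)}\Delta\Psi_\e\dd x\le2\pi\rho\sup_{\partial B_\rho(x_\e)}|\nabla\Psi_\e-\nabla\Psi(x_0)| .
\]
The supremum tends to zero, because the $\Psi_\e$ are convex and $\Psi$ is differentiable at $x_0$. This is a contradiction.
\end{proof}

\section{Proof of the convergence theorem}\label{s:main}

\subsection{The stress and the energy}

\begin{proposition}\label{prop:bulk}
Statements \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:main} hold.
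\end{proposition}

\begin{proof}
Let $\mu$, $\mu'$, $\Pi$ and $\mathfrak d$ be the weak$^*$ limits, as measures, of
\[
\frac{w_\e^2}\e,\qquad \e|\nabla w_\e|^2,\qquad \frac h\e\,\sigma_\e\otimes\sigma_\e,\qquad |\sigma_\e-\sigma|^2 ,
\]
and let $P=Du-\sigma\Le$. Note that $\nabla u_\e-\sigma_\e=\frac h\e\sigma_\e$. Until further notice all measures are restricted to $B\setminus\Sigma$.

In the neighbourhoods given by Lemma~\ref{lem:clear}, the quantities $h/w_\e^2$ and $\gamma_0$ lie between $1$ and a constant which tends to $1$ as $\delta\to0$, by \eqref{eq:gamma}. We pass to the limit there in the nonnegative $3\times3$ matrix $\frac h\e(1,\sigma_\e)\otimes(1,\sigma_\e)$ and in the identity
\[
\frac\e2\Delta w_\e^2=\e|\nabla w_\e|^2+\frac{w_\e^2}\e-\gamma_0\frac h\e|\sigma_\e|^2 ,
\]
whose left-hand side tends to zero in distributions. Then we let $\delta\to0$. The result is that, for some vector field $\mathbf n$,
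\begin{equation}\label{eq:b1}
P=\mathbf n\,\mu,\qquad \Pi\ge\mathbf n\otimes\mathbf n\,\mu,\qquad \tr\Pi=\mu+\mu' .
\end{equation}
Next, $|\sigma_\e|^2+\frac h\e|\sigma_\e|^2=\dive(u_\e\sigma_\e)$ converges to $(\sigma,Du)$. Using $|\sigma|\le1$ and \eqref{eq:b1}, we get
\[
\mathfrak d+\tr\Pi=(\sigma,Du)-|\sigma|^2\Le\le|P|=|\mathbf n|\mu\le\frac{\mu+|\mathbf n|^2\mu}2\le\frac{\mu+\tr\Pi}2=\tr\Pi-\frac{\mu'}2 .
\]
Hence all these inequalities are equalities:
\begin{equation}\label{eq:b2}
\mathfrak d=\mu'=0,\qquad \mu=|P|=(\sigma,Du)-|\sigma|^2\Le,\qquad \Pi=\mathbf n\otimes\mathbf n\,|P| .
\end{equation}
The $\sigma_\e$ are bounded and $\Le(\Sigma)=0$, so $\mathfrak d=0$ gives their strong convergence. The absolutely continuous part of the second identity in \eqref{eq:b2} is $|\nabla u-\sigma|=\sigma\cdot(\nabla u-\sigma)$. Together with $|\sigma|\le1$, this means that $\sigma=\nabla\phi(\nabla u)$. The Cantor part is \ref{C2}, since $D^cu$ does not charge $\Sigma$. Off $\Sigma$ the measure $|P|=\mu\le\Delta\Psi$ vanishes on sets of $\sigma$-finite length, so $\Ha(J_u\setminus\Sigma)=0$.

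By \eqref{eq:b2}, the limit of $e_\e$ off $\Sigma$ is $\frac12|\sigma|^2\Le+|P|=\phi(\nabla u)\Le+|D^cu|$. The limit of $\frac1\e(p\otimes p+q\otimes q)$ off $\Sigma$ is
\[
\sigma\otimes\sigma\,\Le+\Pi=\sigma\otimes\nabla u\,\Le+\nu^c\otimes\nu^c|D^cu| .
\]

We now consider the measures on $\Sigma$. We have $\frac\Xi{2\e}\Id\le D^2\Psi_\e$, and the density in \eqref{eq:hess} has rank one. So the limit of $\Xi/\e$ does not charge $\Sigma$. By \eqref{eq:Psi}, the limits of $e_\e$ and $T_\e$ on $\Sigma$ are $\Theta\Ha$ and $\Theta(\Id-\nu\otimes\nu)\Ha$. Therefore $T=T(u,\Sigma,\Theta)$, and this measure is divergence-free because each $T_\e$ is.
\end{proof}

\subsection{Unfolding of the crack}\label{ss:unfold}
Write $\sigma_\e=(\nabla\psi_\e)^\perp$ and $\sigma=(\nabla\psi)^\perp$, with $\psi_\e\to\psi$ uniformly. At $\Ha$-a.e.\ point of $\Sigma$, the set $\partial\Psi$ is a segment, $u$ has one-sided traces $u^\pm$, and $\psi$ has a tangential derivative. Fix such a point. After a rigid motion and the subtraction of an affine function from $\Psi$ and $\Psi_\e$, the point is the origin and
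\[
\nu=e_2,\qquad \Psi(x)=\Theta x_2^++o(|x|),\qquad \psi(x_1,0)=\psi(0)+\tau x_1+o(x_1).
\]
Take any $r_j\to0$ and let $Q_j=(-r_j,r_j)^2$. We use the index $j$ in place of $\e_j$, and we choose $\e_j\le r_j^2$ so small that
\begin{equation}\label{eq:diag}
\sup_{B_{2r_j}}\bigl(|\Psi_j-\Psi|+|\psi_j-\psi|\bigr)+\int_{B_{2r_j}}\bigl(|\nabla\Psi_j-\nabla\Psi|+|u_j-u|+w_j\bigr)\dd x\le r_j^4 .
\end{equation}
The new normal coordinate and the associated measure on $Q_j$ are
\[
y_j=\partial_2\Psi_j,\qquad \varrho_j=\frac1{r_j}\Delta\Psi_j\,\Le .
\]
The convex functions $\Psi_j(r_j\cdot)/r_j$ converge to $\Theta x_2^+$ uniformly on $B_2$. Hence $\nabla\Psi_j(Q_j)$ lies in a vanishing neighbourhood of the segment $\{0\}\times[0,\Theta]$. Moreover, for each $\delta>0$, we have $y_j\to\Theta$ uniformly on $\{x_2\ge\delta r_j\}$ and $y_j\to0$ uniformly on $\{x_2\le-\delta r_j\}$. It follows that
\begin{equation}\label{eq:small}
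\int_{Q_j}\det D^2\Psi_j\to0,\qquad \frac1{r_j}\int_{Q_j}\partial_{11}\Psi_j\to0,\qquad \Le\bigl(Q_j\cap\{\delta\le y_j\le\Theta-\delta\}\bigr)=o(r_j^2).
\end{equation}
The map $x\mapsto(x_1/r_j,y_j(x))$ is a diffeomorphism of $Q_j$ onto its image, with Jacobian $\partial_{22}\Psi_j/r_j$. By \eqref{eq:small}, the image of $\varrho_j$ under this map converges in total variation to the Lebesgue measure on $(-1,1)\times(0,\Theta)$.

For uniformly bounded sequences of functions on $Q_j$ we write $F_j\approx G_j$ if $\int|F_j-G_j|\dd\varrho_j\to0$. This relation is preserved by sums, products and composition with continuous functions. Put $\hat p=p/\omega$ and $\hat q=q/\omega$. By \eqref{eq:Psi} and \eqref{eq:small},
\[
\frac\Xi{2\omega^2}+\hat p_1^2+\hat q_1^2=\frac{\partial_{11}\Psi_j}{\Delta\Psi_j}\approx0,\qquad \int\frac{\e_j}{\omega^2}\dd\varrho_j=4r_j\to0 .
\]
Since $w_j\le m_{\e_j}k\le\omega$, we deduce that
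\begin{equation}\label{eq:approx}
\frac{\nabla y_j}{\Delta\Psi_j}\approx e_2,\qquad \hat p_2^2+\hat q_2^2\approx1,\qquad \frac{w_j}\omega\approx\frac{m_{\e_j}k}\omega\approx\beta\approx1,\qquad \sigma_j\approx m(t_j)\hat q_2\,e_2 .
\end{equation}

\begin{lemma}\label{lem:profile}
Along a subsequence, there are a Lipschitz function $\tb:[0,\Theta]\to[0,1]$ and a function $\ub:[0,\Theta]\to[-M,M]$, locally Lipschitz in $\{\tb<1\}$, such that
\[
\tb(0)=\tb(\Theta)=0,\qquad \ub(0)=u^-,\qquad \ub(\Theta)=u^+ .
\]
Moreover, extending them by constants, $G(t_j,u_j)\approx G(\tb(y_j),\ub(y_j))$ for every continuous $G$ such that $G(1,\cdot)$ is constant.
\end{lemma}

\begin{proof}
By Fubini's theorem, \eqref{eq:diag} and \eqref{eq:small}, there is a vertical segment $\{x_1=c_j\}$ across $Q_j$ with two properties. First, $\int\partial_{11}\Psi_j\dd x_2\to0$ along it. Second, it contains points with $\pm x_2>r_j/2$ at which $(u_j,w_j)\to(u^\pm,0)$. By Lemma~\ref{lem:jac}, for $x,x'$ on this segment,
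\[
|V_j(x)-V_j(x')|\le C|y_j(x)-y_j(x')|+o(1).
\]
Let $\widetilde V_j(x_1,y)$ denote $V_j$ in the coordinates $(x_1,y_j)$. Along a subsequence, $\widetilde V_j(c_j,\cdot)$ converges uniformly to a Lipschitz map $\overline V$ on $[0,\Theta]$, with end values $(0,\chi(0)u^\mp)$.

For each component we have $\partial_{x_1}\widetilde V_j=(\nabla V_j\wedge\nabla y_j)/\partial_{22}\Psi_j$. Hence, by Lemma~\ref{lem:jac} and \eqref{eq:small},
\[
\iint|\partial_{x_1}\widetilde V_j|\dd x_1\mathrm dy\le C\int_{Q_j}\det D^2\Psi_j\dd x\to0 .
\]
So $\widetilde V_j(x_1,\cdot)\to\overline V$ in $L^1_{\rm loc}(0,\Theta)$, uniformly in $x_1$. In particular $V_j\approx\overline V(y_j)$. Write $\overline V=(\tb,\chi(\tb)\ub)$, with $\ub=0$ where $\tb=1$. To conclude, note that $G(t,u)$ is a continuous function of $(t,\chi(t)u)$ for $|u|\le M$.
\end{proof}

Fix $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^2=1$, and let $\vartheta_j(x)=\vartheta(x_1/r_j)$. For a uniformly bounded sequence $F_j$ we define, along a subsequence, the \emph{average} $\langle F\rangle\in L^\infty(0,\Theta)$ by
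\[
\int F_j\,\zeta(y_j)\vartheta_j^2\dd\varrho_j\to\int_0^\Theta\langle F\rangle\zeta\dd y\qquad\text{for all }\zeta\in C(\R).
\]
Sequences related by $\approx$ have the same average. A factor $G(t_j,u_j)$ as in Lemma~\ref{lem:profile} comes out of an average as $G(\tb,\ub)$. We only need the averages of $\hat p_2$ and $\hat q_2$, and
\[
a=\langle\hat p_2^2\rangle,\qquad b=\langle\hat q_2^2\rangle,\qquad\text{which satisfy }a+b=1 .
\]

\begin{lemma}\label{lem:rule}
Let $\dive W_j=G_j\Delta\Psi_j$ in $Q_j$, with $W_j$ and $G_j$ uniformly bounded. Then $\langle W\cdot e_2\rangle'=\langle G\rangle$ in $\mathcal D'(0,\Theta)$. The same holds with $\le$ in both relations.
\end{lemma}

\begin{proof}
If $0\le\zeta\in C_c^\infty(0,\Theta)$, then $\zeta(y_j)\vartheta_j^2/r_j$ has compact support in $Q_j$ for large $j$. Testing with it gives
\[
\int G_j\zeta(y_j)\vartheta_j^2\dd\varrho_j=-\int W_j\cdot\frac{\nabla y_j}{\Delta\Psi_j}\,\zeta'(y_j)\vartheta_j^2\dd\varrho_j-\frac1{r_j}\int\zeta(y_j)W_j\cdot\nabla\vartheta_j^2\dd x .
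\]
The last term tends to zero by \eqref{eq:small}, and we conclude by \eqref{eq:approx}.
\end{proof}

\begin{proposition}\label{prop:ode}
We have $m(\tb)\ge|\tau|$ on $[0,\Theta]$, and $\langle|\sigma_j-\tau e_2|^2\rangle=0$. Moreover,
\begin{gather}
\ub'=\frac\tau{m^2(\tb)}\qquad\text{in }\{\tb<1\},\label{eq:odeu}\\
(\tb')^2=4\Bigl(1-\frac{\tau^2}{m^2(\tb)}\Bigr),\qquad \tb''=\frac{4\tau^2m'(\tb)}{m^3(\tb)}\qquad\text{in }\{0<\tb<1\}.\label{eq:odet}
\end{gather}
The set $\{\tb=1\}$ is negligible, and so is $\{\tb=0\}$ if $|\tau|<1$.
\end{proposition}

\begin{proof}
\textit{Step 1: the mean traction.}
Let $\zeta\in C_c^\infty(0,\Theta)$ and $\mathcal Z(y)=\int_0^y\zeta$. The function $\mathcal Z(y_j)-\mathcal Z(\Theta)\mathbf 1_{\{x_2>0\}}$ vanishes near the top and the bottom of $Q_j$, and its $L^1$ norm is $o(r_j^2)$. We integrate by parts in the two halves of $Q_j$ and use $\dive\sigma_j=0$:
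\[
\frac1{r_j}\int\vartheta_j^2\,\sigma_j\cdot\nabla\bigl(\mathcal Z(y_j)\bigr)\dd x=\frac{\mathcal Z(\Theta)}{r_j}\int\vartheta_j^2\,\partial_1\psi_j(x_1,0)\dd x_1+o(1).
\]
By one more integration by parts and \eqref{eq:diag}, the right-hand side tends to $\tau\int\zeta$. In view of \eqref{eq:approx}, this means that
\begin{equation}\label{eq:tau}
\langle\sigma_j\cdot e_2\rangle=m(\tb)\langle\hat q_2\rangle=\tau .
\end{equation}
In particular $m(\tb)\ge|\tau|$.

\smallskip\noindent\textit{Step 2: the equation for the displacement.}
Lemma~\ref{lem:rule} with $W_j=t_je_2$ gives $\tb'=2\langle\hat p_2\rangle$. With $W_j=F(t_j)u_je_2$ and $F\in C_c^1([0,1))$, it gives
\[
(F(\tb)\ub)'=F'(\tb)\tb'\ub+F(\tb)\langle\hat q_2\rangle/m(\tb).
\]
By \eqref{eq:tau} this is \eqref{eq:odeu}. Now take $W_j=u_j\sigma_j$, for which $\dive W_j=|\hat q|^2\Delta\Psi_j$. We obtain $b=(\tau\ub)'$ in $(0,\Theta)$. If $\tau\neq0$, then $\tb<1$ everywhere. Hence
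\begin{equation}\label{eq:b}
b=\frac{\tau^2}{m^2(\tb)}\quad\text{if }\tau\neq0,\qquad\qquad b=0\quad\text{if }\tau=0 .
\end{equation}
In both cases $\langle|\sigma_j-\tau e_2|^2\rangle=m^2(\tb)b-\tau^2=0$.

\smallskip\noindent\textit{Step 3: the equation for the damage.}
Let $F\in C^1([0,1])$ and $G(t)=tF(t)$. By \eqref{eq:ELw},
\begin{equation}\label{eq:divw}
\dive\bigl(F(t_j)w_jp\bigr)=\Bigl[F(t_j)\Bigl(|\hat p|^2+\frac{w_j^2}{\omega^2}-\gamma|\hat q|^2\Bigr)+2t_jF'(t_j)|\hat p|^2\Bigr]\Delta\Psi_j ,
\end{equation}
and $\langle F(t_j)w_jp_2\rangle=\frac12G(\tb)\tb'$. On compact subsets of $[0,1)$, $\gamma_0$ converges uniformly to $1-2tm'/m$. This function is continuous, with value $1$ at $t=0$. So, if $F$ vanishes near $t=1$, Lemma~\ref{lem:rule} and $a+b=1$ give
\begin{equation}\label{eq:weak}
\frac14\bigl(G(\tb)\tb'\bigr)'=G'(\tb)\,a+F(\tb)\,\frac{\tb\,m'(\tb)}{m(\tb)}\,b .
\end{equation}
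Near a point of $\{0<\tb<1\}$ we may choose $G=1$, and then $G(t)=t$. We find $\tb''=4b\,m'(\tb)/m(\tb)$ and $(\tb')^2=4a$. With \eqref{eq:b}, this is \eqref{eq:odet}.

Next choose $F=1$ near $t=0$. By \eqref{eq:weak}, $\tb\tb'$ is Lipschitz near $\{\tb=0\}$. It vanishes on this set, so its derivative vanishes a.e.\ there. Hence $1-\tau^2=a=0$ a.e.\ on $\{\tb=0\}$, and this set is negligible if $|\tau|<1$.

Finally, if $\{\tb=1\}$ is not empty, then $\tau=0$ and $a=1$. Take $F=1-t$ in \eqref{eq:divw} and drop the term containing $\gamma$, which is nonpositive. Lemma~\ref{lem:rule} gives
\[
\tfrac14\bigl(\tb(1-\tb)\tb'\bigr)'\le1-2\tb .
\]
So $\tb(1-\tb)\tb'$ has locally bounded variation. The absolutely continuous part of its derivative vanishes a.e.\ on its zero set, which contains $\{\tb=1\}$. On the latter set the inequality reads $0\le-1$, so it is negligible.
\end{proof}

\subsection{Case I: softening regime}\label{ss:I}
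Let $0<|\tau|<1$. Then $\tb<1$. On each connected component of $\{\tb>0\}$ the function $\tb$ is strictly concave, by \eqref{eq:odet}, and it vanishes at the endpoints. So it increases from $0$ to $m^{-1}(|\tau|)$ and then decreases to $0$. Changing variables by means of \eqref{eq:odet}, and using \eqref{eq:odeu} and \eqref{eq:SL}, we see that the component has length $L(|\tau|)$ and that $\ub$ changes across it by $S(|\tau|)\sgn\tau$.

There is therefore a finite number $N\ge1$ of components, and $\tb$ has the same shape on all of them. They cover $[0,\Theta]$ up to a negligible set, and $\ub$ is Lipschitz. Hence
\[
\Theta=NL(|\tau|),\qquad [u]=NS(|\tau|)\sgn\tau .
\]
By Proposition~\ref{prop:g}, this is alternative (I).

\subsection{Case II: complete fracture}
Let $\tau=0$. On each component of $\{0<\tb<1\}$ the function $\tb$ is affine with slope $\pm2$. Each component thus has length $\frac12$, and on it $\tb$ runs from $0$ to $1$ or from $1$ to $0$. The components cover $[0,\Theta]$ up to a negligible set, and $\tb(0)=\tb(\Theta)=0$. So $\Theta=N$ is an integer and $\tb(y)=2\dist(y,\mathbb Z)$. By \eqref{eq:odeu}, $\ub$ is constant between the $N$ points where $\tb=1$. Its jumps $s_1,\dots,s_N$ at these points add up to $[u]$, and $|s_i|\le2M$. It remains to prove that $|s_i|\ge\sfrac$.

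Let $\tb(y_0)=1$, let $c^\pm$ be the values of $\ub$ on the two sides of $y_0$, and suppose that $|c^+-c^-|<\sfrac$. Choose $\kappa>2|m'(1)|$ with $\kappa|c^+-c^-|<\pi$. Let $A$ solve $A''=-\kappa^2A^+-\delta$, with $A=1$ and $A'=0$ at $\frac12(c^++c^-)$. We fix $\delta>0$ so small that $A(c^\pm)>0$.

Let $w_0$ and $I$ be as in \eqref{eq:I}. Let $F\in C^1([0,1];[0,1])$ vanish near $[0,w_0^2]$ and equal $1$ near $t=1$. We have $1/\e_j\le C\Delta\Psi_j$ where $w_j>w_0$, and $I(w_j)\le C$ where $F'(t_j)\neq0$. So Lemma~\ref{lem:barrier} gives, omitting the arguments $t_j$, $u_j$, $w_j$,
\[
\dive\bigl(F\,(A'I\sigma_j-Ap)\bigr)\le C\Delta\Psi_j-\frac\delta{\e_j}FI|q|^2 .
\]
For small $\rho$, let $\zeta\in C_c^\infty(y_0-\rho,y_0+\rho)$ be equal to $1$ near $y_0$ and monotone on each side of $y_0$. Put $\eta_j=\vartheta_j\zeta(y_j)$ and test with $\eta_j^2/r_j$:
\begin{equation}\label{eq:thr}
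\frac1{r_j}\int FA\,p\cdot\nabla\eta_j^2\dd x\le C\int\eta_j^2\dd\varrho_j+\frac1{r_j}\int FI\Bigl(A'\sigma_j\cdot\nabla\eta_j^2-\frac\delta{\e_j}|q|^2\eta_j^2\Bigr)\dd x .
\end{equation}
The constant $C$ in \eqref{eq:thr} does not depend on $\zeta$.

We claim that the last term has nonpositive upper limit. Fix $t_*<1$ larger than the maximum of $\tb$ on $\supp\zeta'$. On $\{t_j\le t_*\}$ the function $FI$ is bounded, so this set contributes at most
\[
C_\zeta\int|\sigma_j|\vartheta_j^2\dd\varrho_j+\frac{C_\zeta}{r_j^2}\Le\bigl(Q_j\cap\{y_j\in\supp\zeta\}\bigr).
\]
This tends to zero by Proposition~\ref{prop:ode} and \eqref{eq:small}. On $\{t_j>t_*\}$ we use Young's inequality, $|\sigma_j|=|q|/k$ and $I\le Ck^2$. This set contributes at most
\[
\frac{C\e_j}{r_j}\int_{\{t_j>t_*\}}|\nabla\eta_j|^2\dd x\le C\int_{\{t_j>t_*\}}\zeta'(y_j)^2\dd\varrho_j+\frac{C\e_j}{r_j},
\]
which tends to zero because $t_j\approx\tb(y_j)$. The claim follows.

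Passing to the limit in \eqref{eq:thr}, we obtain
\[
\frac12\int F(\tb)A(\ub)\sqrt{\tb}\;\tb'\,(\zeta^2)'\dd y\le C\rho .
\]
As $\rho\to0$ the left-hand side tends to $A(c^-)+A(c^+)>0$. This contradiction proves alternative (II).

\subsection{Case III: slip at the critical stress}
Let $|\tau|=1$. Then $m(\tb)\ge1$, so $\tb\equiv0$. By \eqref{eq:odeu} we have $\ub'=\tau$, and hence $[u]=\tau\Theta$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compactness was shown in Section~\ref{s:prelim}. Cover $\Omega$ by countably many balls $B\Subset\Omega$ and take a diagonal subsequence. Then (i) and (ii) are Proposition~\ref{prop:bulk}, and (iii) follows from the three cases above.
\end{proof}

\section{Proof of multiplicity one under a bound on the index}\label{s:index}

Transferring opening between two layers over a length $r$ gains an energy of order $r$. If the layers are at distance $d$, it costs an elastic energy of order $d/r$. We therefore need to know that $d=o(r^2)$, and this follows from the convexity of $\Psi$.

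\begin{lemma}\label{lem:thin}
At $\Ha$-a.e.\ point of $\Sigma$, with the notation of Section~\ref{ss:unfold},
\[
\Le\bigl(Q_j\cap\{\delta\le y_j\le\Theta-\delta\}\bigr)=o(r_j^3)\qquad\text{for every }\delta>0 .
\]
\end{lemma}

\begin{proof}
We first work in fixed coordinates, in a square $[-l,l]^2\subset B$. By symmetry it is enough to treat the points of $\Sigma$ where $\nu_2\ne0$. The function
\[
\Psi^*(x_1,y)=\max_{|x_2|\le l}\bigl(yx_2-\Psi(x_1,x_2)\bigr)
\]
is concave in $x_1$ and convex in $y$. For rational numbers $y_1<y_2$ and $\eta>0$, let
\[
D(x_1)=\Psi^*(x_1,y_2+\eta)-\Psi^*(x_1,y_2)-\Psi^*(x_1,y_1)+\Psi^*(x_1,y_1-\eta)\ge0 .
\]
If $\partial_2\Psi(x_1,x_2)=y$, then $x_2$ is a subgradient of $\Psi^*(x_1,\cdot)$ at $y$. Hence
\begin{equation}\label{eq:diam}
\eta\operatorname{diam}\{x_2:\ \partial_2\Psi(x_1,x_2)\in[y_1,y_2]\}\le D(x_1).
\end{equation}
The function $D$ is a difference of concave functions, so it has a second order Taylor expansion almost everywhere. At a density point of $\{D=0\}$ such an expansion must vanish. Thus there is a negligible set $E\subset\R$, independent of $y_1,y_2,\eta$, such that $D(x_1+s)=o(s^2)$ whenever $D(x_1)=0$ and $x_1\notin E$. By the area formula, the set $\Sigma\cap\{\nu_2\ne0,\ x_1\in E\}$ is $\Ha$-negligible.

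Let $\bar x$ be a jump point of $\nabla\Psi$ inside the square, with $\nu_2\neq0$ and $\bar x_1\notin E$. Let $\mathcal J$ be the projection of $\partial\Psi(\bar x)$ on the second axis. Then $\Psi^*(\bar x_1,\cdot)$ is affine on $\mathcal J$, so $D(\bar x_1)=0$ whenever $[y_1-\eta,y_2+\eta]\subset\mathcal J$. By \eqref{eq:diam},
\[
\Le\bigl(B_r(\bar x)\cap\{\partial_2\Psi\in\mathcal J'\}\bigr)=o(r^3)\qquad\text{for every compact }\mathcal J'\subset\operatorname{int}\mathcal J .
\]
The distance of $\nabla\Psi(x)$ from the segment $\partial\Psi(\bar x)$ tends to zero as $x\to\bar x$. Hence, in the normalization of Section~\ref{ss:unfold}, the set $B_r\cap\{\frac\delta2\le\partial_\nu\Psi\le\Theta-\frac\delta2\}$ has measure $o(r^3)$. We conclude by \eqref{eq:diag} and Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
\textit{Step 1: the second variation.}
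Let $H_\e(t)=t/m_\e^2(t)$ and $H(t)=t/m^2(t)$. The second variation of $\F$ at a critical point $(u,w)$ in the direction $(\eta,wz)$ is
\[
\mathcal Q(\eta,z)=\int\Bigl(\frac\e{k^2}\Bigl|\nabla\eta-\frac{wh'}\e z\sigma\Bigr|^2-\frac{w^2h''}{2\e}|\sigma|^2z^2+\frac{w^2z^2}\e+\e|\nabla(wz)|^2\Bigr)\dd x .
\]
We use $\int|\nabla(wz)|^2=\int(w^2|\nabla z|^2-z^2w\Delta w)$, the equation for $w$, and the identities $wh'=2tH_\e'$ and $w^2h''-wh'=4t^2H_\e''$. This gives
\begin{equation}\label{eq:Q}
\mathcal Q(\eta,z)=\int\Bigl(\frac\e{k^2}\Bigl|\nabla\eta-\frac{2tH_\e'(t)}\e z\sigma\Bigr|^2+\e t|\nabla z|^2-\frac{2t^2H_\e''(t)}\e|\sigma|^2z^2\Bigr)\dd x .
\end{equation}

\smallskip\noindent\textit{Step 2: passage to the limit.}
Consider a point as in Section~\ref{ss:I} at which Lemma~\ref{lem:thin} holds. Take $\alpha\in C_c^\infty(0,\Theta)$ and $\zeta\in C_c^\infty(\{\tb>0\})$. Let $F\in C_c^\infty(0,1)$ equal $1$ near $\tb(\supp\zeta)$, and define
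\[
\eta_j=\vartheta_j\,\alpha(y_j),\qquad z_j=\vartheta_j\,F(t_j)\zeta(y_j).
\]
These functions belong to $C_c^\infty(Q_j)$ for large $j$. We claim that
\begin{equation}\label{eq:Qlim}
\frac{\mathcal Q(\eta_j,z_j)}{r_j}\to\int_0^\Theta\Bigl(m^2(\tb)\bigl(\alpha'-2\tau H'(\tb)\zeta\bigr)^2+\tb^2(\zeta')^2-2\tau^2\,\tb H''(\tb)\zeta^2\Bigr)\dd y .
\end{equation}
The terms containing $\nabla\vartheta_j$ can be neglected. Indeed, since $\e/k^2\le1$, Lemma~\ref{lem:thin} gives
\[
\frac1{r_j}\int_{Q_j}\Bigl(\frac{\e_j}{k^2}\alpha^2(y_j)+\e_j\Bigr)|\nabla\vartheta_j|^2\dd x\le\frac C{r_j^3}\Le\bigl(Q_j\cap\{y_j\in\supp\alpha\}\bigr)+\frac{C\e_j}{r_j}\to0 .
\]
What remains of $\mathcal Q(\eta_j,z_j)/r_j$ is the integral against $\vartheta_j^2\varrho_j$ of
\[
\frac{\omega^2}{k^2}\Bigl|\alpha'\frac{\nabla y_j}{\Delta\Psi_j}-\frac{2t_j}{\omega^2}H_{\e_j}'F\zeta\sigma_j\Bigr|^2
+t_j\omega^2\Bigl|F\zeta'\frac{\nabla y_j}{\Delta\Psi_j}+F'\zeta\frac{\nabla t_j}{\Delta\Psi_j}\Bigr|^2
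-\frac{2t_j^2}{\omega^2}H_{\e_j}''F^2\zeta^2|\sigma_j|^2 .
\]
All factors are uniformly bounded, $H_{\e_j}\to H$ in $C^2(\supp F)$, and $\omega^2/k^2\approx m^2(t_j)$. Moreover $F(\tb)=1$ and $F'(\tb)=0$ on $\supp\zeta$. So \eqref{eq:Qlim} follows from \eqref{eq:approx}, Lemma~\ref{lem:profile} and Proposition~\ref{prop:ode}.

\smallskip\noindent\textit{Step 3: a negative direction.}
Assume that $N\ge2$, and write $L=L(|\tau|)$. Then $\tb(y+L)=\tb(y)$ on $[0,L]$. Let $\zeta_0\in C_c^\infty(0,L)$ equal $1$ on $(\rho,L-\rho)$, with $|\zeta_0'|\le2/\rho$. Set
\[
\zeta(y)=\zeta_0(y)-\zeta_0(y-L),\qquad \alpha(y)=2\tau\int_0^yH'(\tb)\zeta .
\]
Then $\alpha\in C_c^\infty(0,2L)$, and the first term in \eqref{eq:Qlim} vanishes. The second is $O(\rho)$, because $\tb$ is Lipschitz and vanishes at $0$, $L$ and $2L$. By \ref{m1} and \ref{m3}, the function $H'=(1-2tm'/m)/m^2$ has a positive derivative. So the third term is negative and stays away from zero as $\rho\to0$. Fixing a small $\rho$, we get $\mathcal Q(\eta_j,z_j)<0$ for large $j$.

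Suppose now that $N\ge2$ and $0<|\tau|<1$ on a subset of $\Sigma$ of positive length. We can carry out the construction at any finite number of its typical points, with the same $r_j$ and $\e_j$ and along a common subsequence. The resulting negative directions have disjoint supports. Hence the Morse indices are unbounded.
\end{proof}

\section{Construction of a crack of multiplicity two}\label{s:example}

We construct critical points with two parallel cracks, which we then bring together. An odd symmetry removes the instability found in Section~\ref{s:index}. In the symmetric class we minimize under constraints which turn out to be inactive, in the spirit of \cite{KS}.

Fix $\kappa>2|m'(1)|$. In this section $a=\min\{1,\pi/(3\kappa)\}<\sfrac$ is the prescribed elongation and $l=a^2/32$. Let $s$ be a minimum point in
\[
E_0=\min_{s\in\R}\Bigl(\frac{(a-s)^2}{2l}+g(|s|)\Bigr).
\]
Since $E_0\le g(a)<1$, we have $|a-s|\le a/4$. Hence $\tau:=(a-s)/l=g'(s)$, and so $0<s\le a$ and $0<\tau<1$.

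Fix $d\in(0,a^2/128)$. Let $E_\e$ be the one-dimensional version of $\F$ on $(0,l)$. We consider it on pairs in $H^1(0,l)^2$ such that
\begin{equation}\label{eq:adm}
0\le u\le a,\quad 0\le w<1,\quad u(0)=0,\quad u(l)=a,\quad w(l)=0,\quad \frac1d\int_0^du\le\frac a{16}.
\end{equation}

\begin{lemma}\label{lem:1d}
Every pair satisfying \eqref{eq:adm} has $E_\e(u,w)\ge E_0-4\e/d$. Moreover, for small $\e$ there are such pairs $(U_\e,W_\e)$ with $\sup_\e\max W_\e<1$, $W_\e\not\equiv0$, and
\[
E_\e(U_\e,W_\e)\to E_0,\qquad U_\e\to u_d:=\tau x+s\mathbf 1_{\{x>2d\}}\quad\text{in }L^1(0,l).
\]
\end{lemma}

\begin{proof}
For the lower bound we may assume that $E_\e\le1$. Let $\sigma=\e u'/k^2$ and $P(x)=u(x)-\int_0^x\sigma$. Then $P'=h\sigma/\e$, and
\[
E_\e=\frac12\int_0^l\sigma^2+\frac12\int_0^l\Bigl(\frac\e h|P'|^2+\frac{w^2}\e+\e|w'|^2\Bigr).
\]
On an interval $(x_0,x_1)$, the second term is at least
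\[
g(|P(x_1)-P(x_0)|)-\tfrac12w^2(x_0)-\tfrac12w^2(x_1).
\]
To see this, rescale by $\e$, attach exponential tails to $w$, and use \eqref{eq:g} and $m_\e\ge m$.

By Chebyshev's inequality there is $c\in(0,d)$ with $u(c)\le a/8$ and $w^2(c)\le4\e/d$. Put $s_1=P(c)$ and $s_2=P(l)-P(c)$. Since $\int\sigma^2\le2$, we have $|s_1|\le a/4$ and $|P(l)-a|\le a/4$, so $s_2\ge a/2$. Apply the bound above on $(c,l)$, and on $(-c,c)$ after extending $P$ oddly and $w$ evenly. We get
\[
E_\e\ge\frac{(a-s_1-s_2)^2}{2l}+\frac12g(2|s_1|)+g(s_2)-\frac{4\e}d .
\]
By concavity, $g(s_1+s_2)-g(s_2)\le g'(a/2)|s_1|\le\frac12g(2|s_1|)$. The lower bound follows.

Now take the optimal pair for $g(s)$ from Proposition~\ref{prop:g}. Make $\alpha$ constant outside $[-R,R]$, and normalize it affinely so that it runs from $0$ to $s$. Bring $W$ linearly to zero on $R\le|x|\le R+1$. The energy of the new pair $(\alpha_R,W_R)$ tends to $g(s)$ as $R\to\infty$. Set
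\[
U_\e(x)=\tau x+\alpha_R\Bigl(\frac{x-2d}\e\Bigr),\qquad W_\e(x)=W_R\Bigl(\frac{x-2d}\e\Bigr).
\]
We have $\frac\e{\e+h}(\tau+\xi)^2\le\tau^2+\frac\e h\xi^2$ for all $\xi$, and $m_\e/m\to1$ locally uniformly on $[0,1)$. Hence $\limsup E_\e(U_\e,W_\e)\le E_0$ if $R\to\infty$ slowly enough as $\e\to0$. The last constraint in \eqref{eq:adm} holds for small $\e$, since $\frac1d\int_0^du_d\le d/2<a/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Choose $w_0\ge\sup_\e\max W_\e$ such that \eqref{eq:I} holds. Then choose $w_1\in(w_0,1)$ such that $k(w_1)>2k(w_0)$ for small $\e$. Let $\Omega^+=(-1,1)\times(0,l)$. We minimize $\F$ on $\Omega^+$ among the pairs in $H^1$ which equal $(U_\e,W_\e)$ on the vertical sides, satisfy $w\le w_1$, and satisfy \eqref{eq:adm} on almost every vertical segment. The stiffness is bounded from below in this class, so there is a minimizer $(u_\e,w_\e)$.

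\smallskip\noindent\textit{Step 1: the integral constraint is inactive.}
The minimum is at most $2E_\e(U_\e,W_\e)=2E_0+o(1)$. Applying Lemma~\ref{lem:1d} on vertical segments, we obtain
\[
\frac1\e\int_{\Omega^+}(p_1^2+q_1^2)\dd x\to0 .
\]
By \eqref{eq:V} and the Cauchy--Schwarz inequality, $\int_{\Omega^+}|\partial_1V_\e|\to0$. Comparing with the vertical sides, we see that $w_\e(x_1,\cdot)\to0$ and $u_\e(x_1,\cdot)\to u_d$ in $L^1(0,l)$, uniformly in $x_1$. So for small $\e$ the last inequality in \eqref{eq:adm} is strict, uniformly in $x_1$.

Truncating $u$ to $[0,a]$ and replacing $w$ by $|w|$ do not increase the energy. Here $k$ is extended evenly, and it is of class $C^1$ because $h'(0)=0$. Thus all small variations of $u_\e$, and all small nonpositive variations of $w_\e$, may be used. No condition is imposed on $w_\e$ at $x_2=0$. Extend $u_\e$ oddly and $w_\e$ evenly to $\Omega=(-1,1)\times(-l,l)$. Then, with test functions in $H_0^1(\Omega)\cap L^\infty$,
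\begin{equation}\label{eq:ineq}
\dive\sigma_\e=0,\qquad \e^2\Delta w_\e\ge w_\e-kk'|\sigma_\e|^2 .
\end{equation}

\smallskip\noindent\textit{Step 2: the obstacle is inactive.}
Let $A(u)=\cos\kappa u$, so that $\frac12\le A(u_\e)\le1$. Extend $I$ by the constant $I(w_0)$ below $w_0$, and set
\[
\eta=\Bigl(\frac1{2I(w_0)}-\frac{A(u_\e)}{I(w_\e)}\Bigr)^+ .
\]
This function vanishes where $w_\e\le w_0$, and it belongs to $H^1_0(\Omega)\cap L^\infty$. Test the two relations in \eqref{eq:ineq} with $\eta A'(u_\e)I(w_\e)$ and $\eta A(u_\e)$, respectively. This gives the weak form of Lemma~\ref{lem:barrier} with $\delta=0$, and hence
\[
0\le\int_\Omega(A'I\sigma_\e-Ap)\cdot\nabla\eta\dd x=\int_\Omega\frac{\e I^2}{k^2}\nabla\Bigl(\frac AI\Bigr)\cdot\nabla\eta\dd x=-\int_\Omega\frac{\e I^2}{k^2}|\nabla\eta|^2\dd x .
\]
So $\eta=0$, and $I(w_\e)\le2I(w_0)$. By \eqref{eq:I}, $k(w_\e)\le2k(w_0)<k(w_1)$. Thus $w_\e$ stays away from $w_1$, and equality holds in \eqref{eq:ineq}.

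\smallskip\noindent\textit{Step 3: conclusion.}
By Meyers' theorem \cite{Mey}, $\nabla u_\e\in L^{2+\delta}_{\rm loc}$ for some $\delta>0$. Then $w_\e$ is locally H\"older continuous, and $u_\e$ is of class $C^1$. Since $\e^2\Delta w_\e\le w_\e$ and $w_\e\not\equiv0$, the strong maximum principle gives $w_\e>0$. By bootstrapping, $(u_\e,w_\e)$ is smooth, so it is a critical point of $\F$ in $\Omega$.

For small $\e$ its energy is at most $4$, and $|u_\e|\le a$. As $\e\to0$, $u_\e$ converges in $L^1(\Omega)$ to the odd extension of $u_d(x_2)$. Letting $d\to0$ and taking a diagonal sequence, we obtain the limit $u=\tau x_2+s\sgn x_2$. Its stress is $\tau e_2$ and its jump is $2s$, with $\tau=g'(s)\in(0,1)$. By Theorem~\ref{thm:main}, $N=2$.
\end{proof}

\end{document}
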